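\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\wH}{\widetilde H}
\newcommand{\wW}{\widetilde W}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\Bigl\langle #1\Bigr\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\begin{document}
\title{THE LIQUID GROUND STATE OF A DILUTE BOSE--BOSE MIXTURE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Petrov predicted in 2015 that a mixture of two Bose gases, just beyond the
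point where mean-field theory collapses, forms dilute self-bound droplets
whose density is set by the Lee--Huang--Yang energy. We prove this for the
many-body Schr\"odinger operator in $\R^3$ with short-range pair potentials
of small but fixed strength. The potentials are not scaled, and there is no
trap and no three-body force. Binding starts exactly where the scattering
lengths satisfy $a_{+-}^2=a_{++}a_{--}$. Near this threshold the energy per
particle is given by Petrov's functional, uniformly in the particle number,
and the density of a droplet converges to a minimizer. Since one potential is
attractive, the main task is to exclude collapse on every scale between the
range of the forces and the healing length.
\end{abstract}

\section{Introduction}

In 2015 Petrov \cite{P} argued that two dilute Bose gases can combine into a
liquid. Suppose that like particles repel, with scattering lengths
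$a_{++},a_{--}>0$, and that unlike particles attract, with $a_{+-}<0$.
Mean-field theory predicts a collapse once $a_{+-}^2>a_{++}a_{--}$. Just past
this point, however, the negative $\rho^2$ term in the energy density has a
small coefficient, while the positive $\rho^{5/2}$ term of Lee, Huang and
Yang \cite{LHY} does not. The two balance at a very low density. The
resulting droplets were observed three years later \cite{Ca,Se}, and the
effective equation has a literature of its own, see e.g.\ \cite{AS,LX}.

The rigorous theory of the $\rho^{5/2}$ term has so far concerned repulsive
forces. For one species the upper bound is proved in \cite{YY,BCS,BB}. The
lower bound is due to Brietzke and Solovej \cite{BS} for soft potentials and
to Fournais and Solovej \cite{FS} in general. For mixtures with non-negative
potentials, the Gross--Pitaevskii limit is treated in \cite{MNO}. The work
closest to ours is that of Olivieri \cite{O}, who obtained the order of the
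second term for such mixtures, and its coefficient when the potentials are
soft. For potentials with a small attractive part and positive scattering
length, Lee \cite{L} and Yin \cite{Y} obtained the leading term. None of
these systems is self-bound, and we know of no earlier proof of Petrov's
prediction for mixtures.

We prove it here. The two repulsive potentials are kept fixed, and the
strength of the attractive one tends to its critical value. We need the
potentials to be weak, but their strength does not tend to zero. Thus the
scattering lengths cannot be replaced by any finite Born approximation, and
the mean distance between particles becomes infinitely large compared with
the range of the forces. Strong potentials and unequal masses are not
covered.

The guiding idea comes from the proof by Lieb and Solovej \cite{LS} of
Dyson's formula for the two-component charged Bose gas. There, too, a
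self-bound cloud is much larger than the length on which its correlations
live. The kinetic energy is needed in full for the local Bogolubov energy,
and again in full for the gradient of the density. Lieb and Solovej showed
that the two demands concern different parts of the kinetic energy, so that
both can be met in sliding boxes \cite{CLY} of intermediate size. We use this
idea in a dual form. The local energy in a box is shown to survive when
$\nabla$ is replaced by $\nabla+Y$, for a small real vector field $Y$.
Optimizing over $Y$ then produces the gradient term.

The new difficulty is the attraction. For non-negative potentials a crowded
box is harmless, because one may discard some of the interactions. For the
charged gas the local energy is itself the leading attractive term. In our
problem the kinetic and potential energies cancel to leading order, and the
only thing that prevents collapse is the small term we are trying to compute.
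We break this circle by an induction on the size of the box. The hypothesis
is a bound on the pressure in the presence of a fixed attractive impurity. It
implies pointwise bounds on the correlation functions in a somewhat larger
box. These allow us to compute the energy there, which restores the
hypothesis.

Several tools have precedents. Neumann boxes were used at this precision in
\cite{HH}, and their logarithmic boundary error appears in \cite{BoS}.
Completing squares in place of unitary transformations is the method of
\cite{LS,FS,Br}; we do it in configuration space. Correlation functions were
bounded by a heat kernel argument in \cite{LSe}.

Sects.~\ref{sec:def} and \ref{sec:heur} contain the theorem and its heuristic
derivation. The boxes are introduced in Sect.~\ref{sec:loc}, where we also
state the energy estimate for a box that is not too crowded. Its proof
occupies Sects.~\ref{sec:corr}--\ref{sec:quad}: we bound the correlation
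functions, remove the short distance part of the potential, control the
three-body terms created in this way, prove a law of large numbers, and
diagonalize what is left. The induction is carried out in
Sect.~\ref{sec:ind}, and the lower bound is assembled in
Sect.~\ref{sec:lower}. The upper bound is in Sect.~\ref{sec:upper}.

\section{The model and the main theorem}\label{sec:def}

Let $w\ge0$ be smooth, radial and supported in the unit ball of $\R^3$, with
$\int w=1$, and put $v=w*w$. For $N$ particles of species $\sigma_i=\pm$ let
\[
H_N=\sum_{i=1}^N-\Delta_i+\sum_{i<j}g_{\sigma_i\sigma_j}v(x_i-x_j).
\]
Wave functions are always symmetric within each species. We denote by $E(N)$
the bottom of the spectrum, minimized over the $\sigma_i$. Moving clusters
apart shows that $E(N+N')\le E(N)+E(N')$. Since $E(1)=0$, the function $E$ is
non-positive and non-increasing.

Fix $\gamma_\pm>0$. We take $g_{\pm\pm}=\lambda\gamma_\pm$ and
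$-2\lambda\sqrt{\gamma_+\gamma_-}\le g_{+-}=g_{-+}\le0$, with $\lambda>0$
small. The equation $-2\Delta f+g_{\sigma\tau}vf=0$ has a positive radial
solution $f_{\sigma\tau}$ equal to $1-a_{\sigma\tau}/|x|$ for $|x|\ge2$. This
defines the scattering lengths. The Born series gives
$|f-1|\le C\lambda(1+|x|)^{-1}$, $|\nabla f|\le C\lambda(1+|x|)^{-2}$ and
\begin{equation}\label{eq:born}
8\pi a_{\sigma\tau}=g_{\sigma\tau}-c_vg_{\sigma\tau}^2+O(\lambda^3),
\qquad c_v>0 .
\end{equation}
Set
\[
a=\sqrt{a_{++}a_{--}},\qquad
\theta_\pm=\frac{\sqrt{a_{\mp\mp}}}{\sqrt{a_{++}}+\sqrt{a_{--}}},\qquad
\eps=2\theta_+\theta_-\Bigl(\frac{|a_{+-}|}{a}-1\Bigr),
\]
and $L=a\eps^{-3/2}$ when $\eps>0$. The number $\eps$ is an increasing
function of $|g_{+-}|$, and we use it as the parameter.

Petrov's functional is
\[
\cE(\phi)=\int_{\R^3}|\nabla\phi|^2+U(\phi^2),\qquad
U(\rho)=-4\pi\rho^2+\frac{512\sqrt\pi}{15}\rho^{5/2},
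\]
and we put $I(m)=\inf\{\cE(\phi):\phi\ge0,\ \int\phi^2\le m\}$.

We recall the standard properties of $I$. The minimum of $U(\rho)/\rho$ is
$-25\pi^2/3072$. By H\"older's and Sobolev's inequalities,
$\int\phi^4\le C(m^{2/3}\int|\nabla\phi|^2)^{3/5}(\int\phi^5)^{2/5}$, so
$I(m)=0$ for small $m$. The dilation $\phi(s^{-1/3}x)$ multiplies the mass
and $\int U$ by $s$, and the gradient term by $s^{1/3}$. Hence $I(m)/m$ is
continuous, vanishes up to a critical mass $m_c>0$, and then decreases
strictly to $-25\pi^2/3072$. For $m>m_c$ the strict binding inequalities
therefore hold. By concentration-compactness \cite{Li}, minimizing sequences
then converge in $L^2$, up to translations and subsequences, to minimizers of
mass $m$.

\begin{thm}[Petrov's formula]\label{thm:main}
There is $\lambda_0>0$, depending only on $w$ and $\gamma_\pm$, such that for
every fixed $0<\lambda\le\lambda_0$
\begin{equation}\label{eq:main}
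\lim_{\eps\downarrow0}\ \sup_{N\ge1}\
\left|\frac{L^2E(N)}{N}-\frac{I(\eps^{5/2}N)}{\eps^{5/2}N}\right|=0 .
\end{equation}
Suppose moreover that $\eps\downarrow0$ and $\eps^{5/2}N\to m\in(m_c,\infty)$,
and that $\Psi$ is normalized with energy $E(N)+o(NL^{-2})$. Then the
bounded-Lipschitz distance from $\eps^{5/2}\sum_i\delta_{x_i/L}$ to the set
$\{\phi^2dx:\phi\text{ is a minimizer for }I(m)\}$ tends to zero in
probability with respect to $|\Psi|^2$.
\end{thm}

\begin{cl}[The threshold and the bulk liquid]
Let $\lambda\le\lambda_0$. Then $H_N\ge0$ for all $N$ if and only if
$a_{+-}^2\le a_{++}a_{--}$. As $\eps\downarrow0$,
\[
\lim_{N\to\infty}\frac{E(N)}N=-\frac{25\pi^2}{3072}\,\frac{\eps^3}{a^2}\,(1+o(1)).
\]
\end{cl}
\begin{proof}
The limit exists by subadditivity, and (\ref{eq:main}) gives its asymptotics.
It also gives $E(N)\ge-CN\eps^3a^{-2}$ for small $\eps>0$. The first claim
follows because $H_N$ is decreasing in $\eps$.
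\end{proof}

\section{Heuristic derivation of the functional}\label{sec:heur}

Define ``charges'' $e_\pm=\pm(a_{\pm\pm}/\lambda)^{1/2}$. At $\eps=0$ we have
$a_{\sigma\tau}=\lambda e_\sigma e_\tau$. The mean-field energy density
$4\pi\sum a_{\sigma\tau}\rho_\sigma\rho_\tau$ is then a multiple of the square
of the charge density. It enforces neutrality, which means
$\rho_\sigma=\theta_\sigma\rho$. For a neutral gas and $\eps>0$ it equals
$-4\pi\eps a\rho^2$.

At $\eps=0$ only one of the two Bogolubov branches feels the interaction,
namely the oscillation of the charge. As
$\sum a_{\sigma\sigma}\rho_\sigma=a\rho$, its zero-point energy is that of a
single gas with scattering length $a$. With
\[
F(t,s)=\sqrt{t^2+2ts}-t-s+\frac{s^2}{2t},
\]
which is increasing in $s$ and satisfies $0\le F\le s^3/(2t^2)$, this energy
is
\begin{equation}\label{eq:lhy}
\frac1{2(2\pi)^3}\int_{\R^3}F(p^2,8\pi a\rho)\,dp
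=\frac{512\sqrt\pi}{15}(a\rho)^{5/2}.
\end{equation}
The other branch is free and contributes $|\nabla\sqrt\rho|^2$. The
substitution $\rho=\eps^2a^{-3}\phi(x/L)^2$ turns the sum of the three terms
into $\eps^{-5/2}L^{-2}\cE(\phi)$. The momenta that matter in (\ref{eq:lhy})
correspond to the healing length $a/\eps$, and $1\ll a/\eps\ll L$.

\section{Localization into cells}\label{sec:loc}

A \emph{cell} is a rectangular box $Q$ whose longest side is at most three
times its shortest. Let $\Lambda$ be obtained by moving each face of $Q$
outwards by $1$, and put
\[
\ell=|\Lambda|^{1/3},\quad M=\ell/\lambda,\quad K=(\log M)^2,\quad
\xi=\ell/K,\quad \kappa=1-50/\ell .
\]
One should think of $\xi$ as the healing length to which the cell is adapted.
Only cells with $\ell\ge1$ and $\xi\ge1/2$ occur. Hence $\ell$, $M$ and $K$
are as large as we wish if $\lambda_0$ is small.

For a bounded measurable field $Y:\Lambda\to\R^3$ and $\Psi\in H^1(\Lambda^n)$
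define
\[
h_{Q,Y}(\Psi)=\int\kappa\sum_i|(\nabla_i+Y(x_i))\Psi|^2
+\sum_{i<j}g_{\sigma_i\sigma_j}\Bigl(\int_Qw(x_i-z)w(x_j-z)\,dz\Bigr)|\Psi|^2 .
\]
If the particles live in a larger region, we use the same symbol, with a
factor $1_\Lambda(x_i)$ in the kinetic term. The potential involves only
particles in $\Lambda$. By freezing the other particles, every lower bound
proved on $\Lambda^n$ for all $n$ applies in this situation, with $n$ the
number of particles in $\Lambda$.

\begin{lm}[Sliding]\label{lm:slide}
(a) If $Q$ is a cube, then $H_N\ge|Q|^{-1}\int_{\R^3}h_{Q+z,0}\,dz$.

(b) Cut the longest side of a cell $Q$ with $\xi\ge1$ at a point uniformly
distributed in its middle third. The two pieces $Q_1,Q_2$ are cells with
$\ell_j\le0.88\,\ell$ and $\xi/2\le\xi_j\le0.9\,\xi$, and
$h_{Q,Y}\ge{\mathbb E}\,(h_{Q_1,Y}+h_{Q_2,Y})$.
\end{lm}
\begin{proof}
In both cases the potentials add up exactly. In (a) the kinetic energy has
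weight $\kappa|\Lambda|/|Q|\le1$. In (b) we have
$1/3\le(\ell_j/\ell)^3\le2/3+O(1/\ell)$, which gives the bounds on $\ell_j$
and $\xi_j$. A given point lies in $\Lambda_1\cap\Lambda_2$ with probability
at most $6/(\ell-2)$, and
$(1-50/(0.88\ell))(1+6/(\ell-2))\le1-50/\ell$.
\end{proof}

For $y\in\R^3$ let $W_y=\lambda\,\#\{i:x_i\in\Lambda,\ |x_i-y|\le2\}$. A
particle at $y$ interacts with the others through a potential that is at
least $-C_wW_y$, with $C_w$ depending only on $w$ and $\gamma_\pm$.

To study one cell we rescale lengths by $\ell$, so that $|\Lambda|=1$. Let
$\wH$ and $\wW_y$ be the rescaled versions of $\ell^2\kappa^{-1}h_{Q,Y}$ and
$\ell^2\kappa^{-1}W_y$. With $R=1/\ell$ and $w_R=R^{-3}w(\cdot/R)$, the pair
potential in $\wH$ is
\[
V_{\sigma\tau}=\frac{g_{\sigma\tau}}{\kappa\ell}\,v_Q,\qquad
v_Q(x,y)=\int_Qw_R(x-z)w_R(y-z)\,dz .
\]
Note that $MR=1/\lambda$. The condition $|Y|^2\le\lambda\xi^{-3}$ becomes
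$|Y|^2\le K^3/M$. Let $T=-\Delta$ with Neumann conditions on $\Lambda$, and
let $\varphi_p$ be its normalized cosine eigenfunctions,
$T\varphi_p=p^2\varphi_p$. Put $\nu=n/M$, $\bar a=a/\lambda$ and
\[
\cB(\nu)=\frac12\sum_{p\ne0}
F\Bigl(p^2,\ 8\pi\bar a\nu\bigl(1-C(R+K^{-2})|p|\bigr)_+\Bigr).
\]

\begin{thm}[Energy of a cell that is not crowded]\label{thm:cell}
There are constants $t_0$ and $C$ such that the following holds for small
$\lambda$. Let $\xi\ge1$, $0<\eps\le\lambda/\xi$ and $|Y|^2\le K^3/M$. Assume
that
\begin{equation}\label{eq:hyp}
\wH-t_0\wW_y\ge-K^6\quad\text{for all $y$ and all numbers of particles of
the two species.}
\end{equation}
If $\nu\le K^3$ and $\Psi$ is normalized and lies in the spectral subspace
$\wH\le K^8$, then
\begin{align}
(\Psi,\wH\Psi)&\ge\cB(\nu)-4\pi\bar a\,\eps M\nu^2-C(\nu+\nu^2\log M),
\label{eq:cell}\\
(\Psi,\wW_y\Psi)&\le C(1+\nu).\label{eq:imp}
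\end{align}
\end{thm}

The assumptions of this theorem are in force in
Sects.~\ref{sec:corr}--\ref{sec:quad}. We may take $\Psi$ real and $n\ge1$. A
small number $\delta>0$ will be fixed in Sect.~\ref{sec:quad}. We introduce a
cutoff length
\begin{equation}\label{eq:b}
b=1\ \text{ if }\nu\le M^{-\delta/7},\qquad b=M^{-\delta}\ \text{ otherwise},
\end{equation}
and put
\[
\vartheta=\nu b,\qquad m_0=\lceil7/\delta\rceil,\qquad k_0=2m_0+5,\qquad
t_0=C_wk_0 .
\]
We write $A\prec B$, or $A=O_\prec(B)$, if $|A|\le K^{C'}B$ for some $C'$ that
may depend on $\delta$. The exponents in expressions such as $b^{-C}$ and
$M^{-c}$ never depend on $\delta$. Note that $\nu\prec1$, $\vartheta\ge1/M$
and $M\vartheta^{m_0}\prec1$. Finally, $\av{A}=\int A\Psi^2$, and for a field
$Z=(Z_1,\dots,Z_n)$ on $\Lambda^n$ we write $\|Z\|^2=\av{\sum_i|Z_i|^2}$.

\section{A-priori bounds on the correlation functions}\label{sec:corr}

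Let $\mu_m$ be the probability density of any $m$ given particles in the
state $\Psi$. The function $\Psi'=e^{\wH/K^8}\Psi$ lies in the same spectral
subspace and has norm at most $e$. Let $\mu_m'$ be the corresponding density
for $\Psi'$, normalized.

\begin{lm}[Pointwise bounds]\label{lm:corr}
For $m\le k_0$ we have
$\sqrt{\mu_m}\le C_m+O_\prec(\|\mu_m'-1\|_1^{1/2})$. In particular
$\mu_m\prec1$.
\end{lm}
\begin{proof}
Write $\wH=\wH_m+{\mathcal V}(x)$, where $\wH_m$ is the Hamiltonian of the
$m$ particles, $x$ denotes their positions, and ${\mathcal V}(x)$ acts on the
others. Averaging (\ref{eq:hyp}) over $y=x_1,\dots,x_m$ gives
${\mathcal V}(x)\ge-K^6$. The semigroup of $\wH_m$ preserves positivity. The
Trotter formula therefore gives, with $s=K^{-8}$,
\[
\sqrt{\mu_m}\le e^{1+sK^6}\,e^{-s\wH_m}\sqrt{\mu_m'} .
\]

The form $\int|(\nabla+Y)\varphi|^2$ on $H^1(\Lambda)$ has bounded measurable
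coefficients. Its heat kernel is thus at most $Cs^{-3/2}e^{-c|x-y|^2/s}$ for
$s\le1$ (see \cite{Da} or \cite[Ch.~6]{Ou}). The constants are uniform, as one
sees by mapping $\Lambda$ to the unit cube. The pair potential is bounded by
$CM^{-1}R^{-3}1_{|x-y|\le2R}$, whose Newtonian potential is at most
$C/(MR)=C\lambda$. For small $\lambda$ the Dyson series therefore shows that
$e^{-s\wH_m}$ is bounded by $C_m$ on $L^\infty$, and the same holds with the
potential doubled. Cauchy--Schwarz in the Trotter formula then bounds it by
$C_ms^{-3m/4}$ from $L^2$ to $L^\infty$. Apply these two bounds to $1$ and to
$\sqrt{\mu_m'}-1$.
\end{proof}

\section{The short distance part of the potential}\label{sec:short}

We often omit species indices, and write $r=|x-y|$. Let
\[
k^\infty(x,y)=-\nabla_x\log f(\ell(x-y)),\qquad
G^\infty=\frac g\ell\,w_R*w_R(x-y)-2|k^\infty|^2 .
\]
By the scattering equation, $G^\infty$ is the Laplacian on $\R^6$ of
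$\log f(\ell(x-y))$. Hence
\begin{equation}\label{eq:kinf}
k^\infty=\nabla_x\int_0^\infty e^{s\Delta}G^\infty ds,\qquad
\int_{\R^3}G^\infty_{\sigma\tau}\,dy=\frac{8\pi a_{\sigma\tau}}\ell,\qquad
|k^\infty|\le\frac C{M(r+R)^2}.
\end{equation}
On $\Lambda^2$ define $G$ and $G'$ by
\[
G=V-2|k^\infty|^2=\beta e_\sigma e_\tau v_Q+G',\qquad\beta=\frac{8\pi}{\kappa M}.
\]
Let $\cP_s$ be the Neumann heat semigroup on $\Lambda^2$. We define vector
kernels $k$, $\bar k$ and a matrix kernel $A$ by
\[
\nabla_x\int_0^{b^2}\!\cP_sG\,ds=k(x,y)+\bar k(x),\quad
\int_\Lambda k\,dy=0,\quad A(x,\cdot)=-\nabla T^{-1}k(x,\cdot).
\]
Thus $k=\dv_yA$, with no flux through $\partial\Lambda$. Writing
$k_{ij}=k_{\sigma_i\sigma_j}(x_i,x_j)$, and similarly for other kernels, we set
\[
X_i=\sum_{j\ne i}k_{ij},\qquad
\bar X_i=\sum_{j\ne i}\bar k_{\sigma_i\sigma_j}(x_i),\qquad
q=\sum_ie_i,\qquad n_e=\sum_ie_i^2 ,
\]
where $e_i=e_{\sigma_i}$.

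The soft potential that will replace $V$ is $V_b=\beta\cP_{b^2}v_Q$. It is a
non-negative operator on $L^2(\Lambda)$, and $(1,V_b1)=\beta|Q|$. Put
\[
\psi_0=\frac{V_b1}{\beta|Q|},\qquad
V_b'=V_b-\beta|Q|\,\psi_0\otimes\psi_0,\qquad
u_0=\int_0^\infty\cP_sV_b'\,ds .
\]
Then $0\le\psi_0\le2$, $\int\psi_0=1$, $V_b'1=0$ and $0\le V_b'\le C/M$ as an
operator. Moreover $Tu_0+u_0T=V_b'$.

Finally, let $\bar r=r+1/M$ and
\[
\alpha=\frac b{M\bar r(\bar r+b)}\le1 .
\]

\begin{lm}[Properties of the kernels]\label{lm:ker}\hfill

(a) $k\prec\alpha/\bar r$, $A\prec\alpha$ and
$|\nabla_xu_0|\le CM^{-1}(r+b)^{-2}$.

(b) The operator norm of $A$ on $L^2(\Lambda;\R^3)$ is at most $Cb^{4/3}/M$.
Moreover $|\bar X_i|\le\bar z(x_i)$ for a function $\bar z\prec\vartheta$ with
$\sqrt n\,\|\bar z\|_2\prec\nu^{1/2}b^{4/3}|q|M^{-1/2}+\vartheta$.

(c) $\cP_{b^2}G'\prec M^{-2}b^{-C}$ and
$\iint G'_{\sigma\tau}=8\pi(a_{\sigma\tau}-\lambda e_\sigma e_\tau)/\ell
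+O(M^{-2}\log M)$.

(d) $\iint\bigl|\,|k^\infty|^2-|k+e_\sigma e_\tau\nabla_xu_0|^2\bigr|
\le CM^{-2}\log M$.
\end{lm}
\begin{proof}
(a) Both $G$ and $\beta v_Q$ are bounded by $CM^{-1}R(r+R)^{-4}$, a multiple
of the Poisson kernel. By reflection, for $s\le1$ the gradient of the kernel
of $\cP_s$ is at most $Cs^{-1/2}$ times a Gaussian of width $C\sqrt s$. A
Gaussian is dominated by a Poisson kernel of the same width, and Poisson
kernels form a convolution semigroup. So
\begin{equation}\label{eq:heat}
|\nabla\cP_sG|+|\nabla\cP_s\beta v_Q|\le CM^{-1}s^{-1/2}(r+R+\sqrt s)^{-3}
\qquad(s\le1).
\end{equation}
For $s\ge1$ the bound is $CM^{-1}e^{-cs}$. Integration in $s$ gives the bound
on $k$, and also $|\bar k|\le C/M$ and $\bar k\prec b/M$. It gives the bound
on $u_0$ as well, because $|V_b-V_b'|\le C/M$ and
\begin{equation}\label{eq:sup}
\Bigl\|\nabla\int_0^\infty\cP_s\zeta\,ds\Bigr\|_\infty\le C\|\zeta\|_\infty .
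\end{equation}
The bound on $A$ follows since the kernel of $\nabla T^{-1}$ is at most
$C|y-y'|^{-2}$.

(b) Multiplication by the indicator of a box is bounded on $H^{1/3}(\R^3)$,
uniformly in the box \cite{St}. Also, $\|(1+T)^{1/6}\varphi\|_2$ is equivalent
to the $H^{1/3}$ norm of the extension of $\varphi$ by zero. The operators
$G$ and $\beta v_Q$ are built from such multiplications and from
convolutions. Their norms on $H^{1/3}$ are therefore at most $C/M$. Hence, on
functions of mean zero,
\[
\|A\|\le\int_0^{b^2}\|T^{1/2}e^{-sT}Ge^{-sT}T^{-1/2}\|\,ds
\le\frac CM\int_0^{b^2}s^{-1/3}ds\le\frac{Cb^{4/3}}M .
\]
Next, $\bar k=\nabla\int_0^{b^2}e^{-sT}G1\,ds$. By the same estimate, the part
$\beta e_\sigma e_\tau v_Q$ of $G$ contributes at most $C(|q|+1)b^{4/3}/M$ to
$\|\bar z\|_2$. The part $G'$ contributes at most $Cnb\|G'1\|_2$, and the
proof of (c) shows that $\|G'1\|_2\prec M^{-3/2}$.

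(c) Let $c_{\sigma\tau}=2\int_{\R^3}|k^\infty|^2dy
=(g_{\sigma\tau}-8\pi a_{\sigma\tau})/\ell=O(\lambda/M)$. Then
$G'=d\,v_Q+G''$, where
\[
G''=c_{\sigma\tau}v_Q-2|k^\infty|^2,\qquad
d=\frac{8\pi(a_{\sigma\tau}-\lambda e_\sigma e_\tau)}{\kappa\ell}+O(M^{-2})
=O(KM^{-2}).
\]
We have $\int v_Q\,dy=1$ at distance $2R$ or more from $\partial\Lambda$.
Thus (\ref{eq:kinf}) gives
\[
\Bigl|\int_\Lambda G''dy\Bigr|\le\frac{CM^{-2}}{R+{\rm dist}(x,\partial\Lambda)},
\qquad\int_\Lambda|G''|\,r\,dy\le CM^{-2}\log M .
\]
Since $KR\le1$, the formula for $\iint G'$ follows. Writing
$\zeta(x,y)=\zeta(x,x)+O(r\|\zeta\|_{C^1})$ we also get
$\iint G'\zeta\prec M^{-2}\|\zeta\|_{C^1}$. Take for $\zeta$ the heat kernel.

(d) Let $k^0=\nabla_x\int_0^\infty\cP_sG\,ds$. By (c) and (\ref{eq:sup}),
$k+e_\sigma e_\tau\nabla_xu_0=k^0+O(1/M)$. By (\ref{eq:heat}),
$|k^0|\le CM^{-1}(r+R)^{-2}$. So it suffices to prove that
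\begin{equation}\label{eq:L1}
\iint(r+R)^{-2}|k^0-k^\infty|\le CM^{-1}\log M .
\end{equation}
Times $s\ge1$ contribute $O(1/M)$ to both $k^0$ and $k^\infty$. For $s\le1$
write $\cP_sG=e^{s\Delta}G^{\rm ext}$, where $G^{\rm ext}$ is the extension of
$G$ to $\R^6$ by reflections. Gaussian averages of $(r+R)^{-2}$ of width
$\sqrt s$ are at most $C(R+\sqrt s)^{-2}$. These times therefore contribute
at most
\[
C\int_0^1\frac{ds}{\sqrt s\,(R+\sqrt s)^2}\int_{\R^6}
|G^{\rm ext}-G^\infty|\,e^{-c\,{\rm dist}(\cdot,\Lambda^2)^2/s}.
\]
The inner integral over $\Lambda^2$ is at most $CR/M$. Outside $\Lambda^2$
one of the two variables lies outside $\Lambda$. Integrating the other one
first gives $C/M$, and the remaining integral gives $C\sqrt s$. As
$R\ge1/M$, (\ref{eq:L1}) follows.
\end{proof}

\section{Bound on the three-body terms}\label{sec:three}

On the set where $\Psi\ne0$ put $\Sigma=-\nabla\Psi/\Psi-X$. For a field $Z$
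with vanishing normal component, integration by parts reads
\begin{equation}\label{eq:ibp}
\av{\dv Z}=2\av{Z\cdot(X+\Sigma)} .
\end{equation}
The square $|X|^2$ contains the three-body term
$\sum k_{ij}\cdot k_{il}$, which is far too large to be estimated by its
absolute value. We shall use repeatedly that $k$ is a divergence. Each
integration by parts adds a particle and gains a factor $\vartheta$.

A \emph{link} from $i$ to $j$ is one of the matrices $A_{ij}$ and
$A_{ji}^{\sf T}$. Let ${\bf A}_{i_0\dots i_m}$ be a product of $m$ links along
the path $i_0,\dots,i_m$; for $m=0$ it is the identity. With all indices in a
sum distinct from each other and from $i_0$, define
\begin{align*}
X^{[m]}_{i_0}&=\sum{\bf A}_{i_0\dots i_m}k_{i_mj},&
\cC_m&=\sum k_{i_0l}\cdot{\bf A}_{i_0\dots i_m}k_{i_mj},\\
Z^{(m)}_{i_0}&=\sum{\bf A}_{i_0\dots i_m}Z_{i_m},&
\cT_m&=\sum\av{({\bf A}_{i_0\dots i_m}A_{i_mj}):\nabla_jZ_{i_0}} .
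\end{align*}
In the right column $i_0$ is summed too, and
$A:\nabla Z=\sum A^{\mu\mu'}\partial_{\mu'}Z^\mu$. Each symbol stands for
finitely many objects, one for each choice of links. Our bounds hold for all
choices, and maxima include them. Note that $X^{[0]}=X$ and
$|X|^2=\sum_{i\ne j}|k_{ij}|^2+\cC_0$.

Products of kernels are described by graphs with $A$-edges and $k$-edges. By
Lemmas~\ref{lm:corr} and \ref{lm:ker}(a), their expectations are estimated by
Lebesgue integrals of products of $\alpha$ and $\alpha/\bar r$. On a ball of
fixed radius
\begin{equation}\label{eq:norms}
\begin{gathered}
\|\alpha\|_1+\|\alpha/\bar r\|_1\prec\frac bM,\qquad
\|\alpha\|_2\prec\frac{b^{1/2}}M,\qquad
\|\alpha/\bar r\|_{4/3}\prec\frac{b^{1/4}}M,\\
\|\alpha^2/\bar r\|_1\prec M^{-2},\qquad\|\alpha^2/\bar r^2\|_1\prec M^{-1}.
\end{gathered}
\end{equation}
In particular, summing over a vertex attached by a single edge gives a factor
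$\vartheta$. An $A$-edge may always be dropped, since $\alpha\le1$.

\begin{lm}[Graphs with a cycle]\label{lm:graph}
Consider a connected multigraph with between $3$ and $k_0$ vertices, with two
$k$-edges and otherwise $A$-edges. If the $k$-edges join the same two
vertices, merge them, and assume that no $A$-edge joins these vertices. If
the resulting graph has a cycle, then the expectation of the sum over distinct
labels of the product of the absolute values is $O_\prec(\nu^3b)$.
\end{lm}
\begin{proof}
Drop $A$-edges until the graph is connected with exactly one cycle. It then
has equally many edges and vertices. By Young's inequality and
(\ref{eq:norms}) each edge yields $1/M$, and it remains to find a factor $b$.
If the cycle has two $A$-edges, use $\|\alpha\|_2^2$. This is always the case
when the $k$-edges were merged. If the cycle consists of one $A$-edge and two
$k$-edges, use $\|\alpha\|_2\|\alpha/\bar r\|_{4/3}^2$. If it consists of one
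edge of each kind, use $\|\alpha^2/\bar r\|_1$; an edge outside the cycle then
supplies $b$.
\end{proof}

\begin{lm}[Control of the chains]\label{lm:chain}
Let $|Z_i|\le z(x_i)$ and $|\nabla_jZ_i|\le z'$ for $j\ne i$, where $z'$ is a
constant. For $0\le m\le m_0$,
\begin{gather}
\|Z^{(m+1)}\|^2\prec n\|z\|_2^2\,(\vartheta^{2m+2}+\vartheta/M),\qquad
\cT_m\prec nz'\vartheta^{m+1},\label{eq:c1}\\
\av{Z\cdot X^{[m]}}+\cT_m\prec
\max_{m<m'\le m_0}|\cT_{m'}|+\max_{m<m'\le m_0+1}\|Z^{(m')}\|\,\|\Sigma\|
+\nu^2\|z\|_2,\label{eq:c2}\\
\av{Z\cdot X^{[m]}}\prec\vartheta\sqrt n\,\|z\|_2\|\Sigma\|+n\vartheta z'
+\nu^2\|z\|_2 .\label{eq:c3}
\end{gather}
Furthermore,
\begin{equation}\label{eq:c4}
|\av{\cC_0}|\le\tfrac14\|\Sigma-Z\|^2
+O_\prec\Bigl(\nu^3b+\max_{1\le m\le m_0}|\av{Z\cdot X^{[m]}}|\Bigr).
\end{equation}
\end{lm}
\begin{proof}
The square $|Z^{(m+1)}|^2$ is a sum over two paths from a common vertex. Use
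$2|Z_i||Z_{i'}|\le z(x_i)^2+z(x_{i'})^2$ at their ends. Paths that do not meet
again form a tree and give $\vartheta^{2m+2}$. Otherwise there is a cycle of
$A$-edges, which gives $n\|\alpha\|_2^2\prec\vartheta/M$. The graph of $\cT_m$
is a path. This proves (\ref{eq:c1}).

In $\av{Z\cdot X^{[m]}}$ write $k_{i_mj}=\dv_jA_{i_mj}$ and integrate by parts
in $x_j$. In the resulting factor $X_j=\sum_{j'}k_{jj'}$ the index $j'$ is
either new or already on the path. Thus
\[
\av{Z\cdot X^{[m]}}+\cT_m=2\av{Z\cdot X^{[m+1]}}+2\av{Z^{(m+1)}\cdot\Sigma}
+O_\prec(\nu^2\|z\|_2).
\]
The last term comes from the old indices. They close a cycle with one
$k$-edge, which we estimate as in Lemma~\ref{lm:graph}. We iterate until
$\av{Z\cdot X^{[m_0+1]}}\prec n\vartheta^{m_0+2}\|z\|_2\prec\nu^2\|z\|_2$.
This gives (\ref{eq:c2}). Then (\ref{eq:c3}) follows from (\ref{eq:c1}) and
$\vartheta\ge1/M$.

The same integration by parts, with Lemma~\ref{lm:graph} for the old indices,
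gives
\[
\av{\cC_m}=2\av{\cC_{m+1}}+2\av{X^{[m+1]}\cdot(\Sigma-Z)}
+2\av{X^{[m+1]}\cdot Z}+O_\prec(\nu^3b).
\]
We also have $\|X^{[m+1]}\|^2=\av{\cC_{2m+2}}+O_\prec(\nu^3b)$. Indeed,
Lemma~\ref{lm:graph} applies to two paths that meet again. If their
$k$-edges coincide, then two pairs of vertices have been identified, so a
cycle remains after merging, and neither path has an $A$-edge on that pair.

We claim that for every fixed $\eta>0$, $|\av{\cC_m}|$ is bounded by
$\eta\|\Sigma-Z\|^2$ plus the error in (\ref{eq:c4}). For $m_0\le m\le2m_0$
this holds since $\av{\cC_m}\prec n\vartheta^{m+2}\prec\nu^3b$. For smaller
$m$ it follows by downward induction from the last two relations and
Cauchy--Schwarz.
\end{proof}

\section{A-priori bounds on the charge and the density fluctuations}
\label{sec:apriori}

Define
\begin{align*}
\cD&=\|\Sigma-Y\|^2+\tfrac12\beta|Q|\Av{\Bigl(\sum_ie_i\psi_0(x_i)\Bigr)^2},\\
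\Pi&=\tfrac12\sum_{i,j}e_ie_jV_b'(x_i,x_j)-\tfrac12\sum_ie_i^2V_b(x_i,x_i),
\end{align*}
where $Y$ also denotes the field $(Y(x_i))_i$. Since $\|Y\|^2\prec\nu$, we
have $\|\Sigma\|^2\prec\cD+\nu$.

\begin{lm}[The energy in terms of the soft potential]\label{lm:first}
We have $q^2/M\prec\cD+\nu$ and
\begin{multline}\label{eq:id}
(\Psi,\wH\Psi)=\cD+\av\Pi+\Av{\sum_{i<j}(\cP_{b^2}G')_{ij}}
+\Av{\sum_{i\ne j}|k^\infty_{ij}|^2-|k_{ij}|^2}-\av{\cC_0}\\
+O_\prec\bigl(\nu^{1/2}b^{4/3}\cD+\nu^{3/2}b^{2/3}\bigr).
\end{multline}
The quantities $\av{Y\cdot X^{[m]}}$ are bounded by the same error term.
Moreover,
\begin{equation}\label{eq:first}
(\Psi,\wH\Psi)\ge\tfrac12\cD-C\nu b^{-3}-O_\prec(\nu^{3/2}b^{-C}).
\end{equation}
\end{lm}
\begin{proof}
The kinetic energy is $\|\Sigma+X-Y\|^2$. By (\ref{eq:ibp}) it equals
\[
\|\Sigma-Y\|^2+\av{\dv X-|X|^2}-2\av{Y\cdot X}.
\]
By construction $\dv(X+\bar X)=\sum_{i<j}(\cP_{b^2}G-G)_{ij}$. Using
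(\ref{eq:ibp}) for $\bar X$, we obtain (\ref{eq:id}) with the exact remainder
$-2\av{(Y+\bar X)\cdot X}-2\av{\bar X\cdot\Sigma}$.

Apply (\ref{eq:ibp}) and (\ref{eq:c3}) to the bounded field
$Z_i=-e_i\nabla T^{-1}(\psi_0-1)(x_i)$. This gives
$\av{\sum_ie_i\psi_0(x_i)}-q\prec\sqrt n\,\|\Sigma\|+\nu^2$, and hence the
bound on $q$. By (\ref{eq:c3}) and Lemma~\ref{lm:ker}(b), the remainder and
the $\av{Y\cdot X^{[m]}}$ are now
\[
\prec\nu^{1/2}b^{4/3}(\cD+\nu)+\vartheta\|\Sigma\|+\nu^2(\vartheta+M^{-1/2}).
\]
Since $\vartheta\|\Sigma\|\le\nu^{1/2}b^{4/3}\|\Sigma\|^2+\nu^{3/2}b^{2/3}$,
this is the stated error.

For (\ref{eq:first}) use $\Pi\ge-C\nu b^{-3}$ and (\ref{eq:c4}) with $Z=Y$.
The two pair sums in (\ref{eq:id}) are $O_\prec(\nu^2b^{-C})$ by
Lemmas~\ref{lm:corr} and \ref{lm:ker}.
\end{proof}

If $\nu\le M^{-\delta/7}$, then $b=1$ and (\ref{eq:first}) gives
$(\Psi,\wH\Psi)\ge-C\nu$. Also $\cB(\nu)\le C\nu^3$, and
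$\av{\wW_y}\le C\nu\|\mu_1\|_\infty\le1$. This proves Theorem~\ref{thm:cell}
in the first case of (\ref{eq:b}).

From now on $b=M^{-\delta}$ and $\nu>b^{1/7}$. As $(\Psi,\wH\Psi)\le K^8$, we
have
\begin{equation}\label{eq:q}
\cD\prec b^{-C},\qquad q\prec M^{1/2}b^{-C}.
\end{equation}
The species numbers satisfy $n_\sigma=\theta_\sigma n+O(|q|)$, and
$n_e=\bar an+O(|q|)$. For small $\delta$ they are all comparable to $n$.

\begin{lm}[Law of large numbers]\label{lm:lln}
For $p\ne0$ we have
$\av{|\sum_{\sigma_i=\sigma}\varphi_p(x_i)|}\prec|p|M^{1/2}b^{-C}$. Let
$m\le k_0$, and let $S$ be the sum of $\zeta(x_{i_1},\dots,x_{i_m})$ over
distinct particles of prescribed species $\tau_1,\dots,\tau_m$. Then
\begin{equation}\label{eq:lln}
\Av{\Bigl|S-n_{\tau_1}\cdots n_{\tau_m}\int\zeta\Bigr|}
\prec n^mM^{-c_m}\|\zeta\|_{4/3},
\end{equation}
where $c_m>0$ depends only on $m$. Finally, $\mu_1,\mu_2\le C$.
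\end{lm}
\begin{proof}
Let $B=\sum_{\sigma_i=\sigma}\varphi_p(x_i)$. For $\sigma_i=\sigma$ put
$Z_i=-\tanh(B/\sqrt M)\,p^{-2}\nabla\varphi_p(x_i)$, and put $Z_i=0$
otherwise. Then $z\le C$, $z'\le C|p|M^{-1/2}$ and
$\dv Z=|B|+O_\prec(|p|\sqrt M)$. The first claim follows from
(\ref{eq:ibp}), (\ref{eq:c3}) and (\ref{eq:q}).

By the symmetry of $\Psi$, every non-constant cosine coefficient of $\mu_m$,
with frequency $p\in\R^{3m}$, is therefore $O_\prec(|p|M^{-1/4})$. By
(\ref{eq:norms}), $\int|\nabla\Psi|^2\le2\|\Sigma\|^2+2\|X\|^2\prec n$. So
symmetry also gives $\|\nabla\mu_m\|_1\prec1$. Smoothing with the heat kernel
for a time $s$, we find
\[
\|\mu_m-1\|_1\prec\sqrt s+M^{-1/4}s^{-(3m+1)/2}.
\]
For a suitable $s$ this is a negative power of $M$. The argument applies to
all $m\le2k_0$.

For bounded $\zeta$, expanding the square now gives
\[
\Av{\Bigl(S-n_{\tau_1}\cdots n_{\tau_m}\int\zeta\Bigr)^2}\le
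C_mn^{2m}\|\zeta\|_\infty^2\bigl(n^{-1}+\|\mu_{2m}-1\|_1\bigr).
\]
In general, truncate $\zeta$ at height $M^{c}\|\zeta\|_{4/3}$ with $c$ small.
The rest has $L^1$ norm at most $M^{-c/3}\|\zeta\|_{4/3}$ and is handled by
$\mu_m\prec1$. This proves (\ref{eq:lln}).

All of this applies to $\Psi'$ as well. So $\mu_m'$ is close to $1$ in $L^1$,
and Lemma~\ref{lm:corr} gives the last claim.
\end{proof}

In particular (\ref{eq:imp}) holds.

\section{Diagonalizing the soft potential}\label{sec:quad}

We now prove (\ref{eq:cell}). Let $\eta=b^{7/6}$. Let $V''$ be the compression
of $(1-\eta)^{-1}V_b'$ to the modes $0<|p|\le b^{-2}$. The omitted part of
$V_b'$, with its derivatives, is smaller than any power of $1/M$, because of
the factors $e^{-b^2p^2}$. We ignore it, and likewise in $u_0$. On these modes
define the real symmetric matrix $u$ by
\[
1+2n_eu=T^{-1/2}\bigl(T^{1/2}(T+2n_eV'')T^{1/2}\bigr)^{1/2}T^{-1/2}.
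\]
Then $(1+2n_eu)T(1+2n_eu)=T+2n_eV''$, that is,
\begin{equation}\label{eq:ric}
V''=Tu+uT+2n_e\,uTu .
\end{equation}
For a kernel $\zeta$ put
$J(\zeta)=\sum_{\sigma,\tau}n_\sigma n_\tau e_\sigma e_\tau
\iint k_{\sigma\tau}\cdot\nabla_x\zeta$.

\begin{lm}[Bogolubov's energy]\label{lm:bog}
We have $0\le T^{1/2}uT^{1/2}\le C/M$ and
\begin{gather}
J(u_0)-(1-\eta)J(u)\prec b^{1/2},\label{eq:J}\\
n_e^2\tr(u_0Tu_0)-(1-\eta)n_e^2\tr(uTu)\ge\cB(\nu)-O_\prec(b^{1/6}).
\label{eq:B}
\end{gather}
\end{lm}
\begin{proof}
The square root is operator monotone, so $u\ge0$. Put $u_1=u_0/(1-\eta)$,
which solves $Tu_1+u_1T=V''$. By (\ref{eq:ric}), $\zeta=u_1-u$ solves
$T\zeta+\zeta T=2n_euTu$. Hence $\zeta\ge0$ and $u\le u_1\le CM^{-1}T^{-1}$.

Looking at matrix elements, and using $\sum_{p\ne0}|p|^{-4}\le C$, we get
\[
\|T^{1/2}\zeta T^{1/2}\|_{\rm HS}\le n_e\|uTu\|_{\rm HS}\le CnM^{-2}.
\]
Since $k=\dv_yA$, we have
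$|J(\zeta)|\le Cn^2\|A\|_{\rm HS}\|T^{1/2}\zeta T^{1/2}\|_{\rm HS}
\prec b^{1/2}$. This is (\ref{eq:J}).

Let $S_\omega=T^{1/2}(T^2+\omega^2)^{-1/2}$ and
$O_\omega=2n_eS_\omega V''S_\omega$. We use the trace of (\ref{eq:ric}) and
the formula $\int_0^\infty\log\frac{s^2+\omega^2}{t^2+\omega^2}\,d\omega=\pi(s-t)$.
They give
\begin{align*}
-n_e^2\tr(uTu)&=\tfrac12\tr\Bigl[\bigl(T^{1/2}(T+2n_eV'')T^{1/2}\bigr)^{1/2}
-T-n_eV''\Bigr]\\
&=\frac1{2\pi}\int_0^\infty\tr[\log(1+O_\omega)-O_\omega]\,d\omega .
\end{align*}
Also,
\[
n_e^2\tr(u_1Tu_1)=\frac{n_e^2}2\sum_{p,p'}\frac{|V''_{pp'}|^2}{p^2+p'^2}
=\frac1{4\pi}\int_0^\infty\tr O_\omega^2\,d\omega .
\]
The function $\log(1+x)-x+x^2/2$ is convex for $x\ge0$. The sum of the two
expressions can therefore only decrease if $O_\omega$ is replaced by its
diagonal. So it is at least $\frac12\sum_pF(p^2,n_eV''_{pp})$. Now
\[
(V_b')_{pp}=\beta e^{-2b^2p^2}\widehat w(Rp)^2\int_Q\varphi_p^2-O(\beta R^2)
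\ge\beta\bigl(1-C(R+b)|p|\bigr).
\]
With (\ref{eq:q}) this shows that the sum is at least $\cB(\nu)$. Finally,
$\cB(\nu)\prec1$, and $n_e^2\tr(u_0Tu_0)\prec1/b$ by Lemma~\ref{lm:ker}(a). So
the factors $1-\eta$ cost $O_\prec(\eta/b)$.
\end{proof}

Let $B=\sum_pB_p\varphi_p$, with $B_p=\sum_ie_i\varphi_p(x_i)$ and
$0<|p|\le b^{-2}$. The field that describes the long range correlations is
\[
\Xi_i=\chi\,e_i\nabla(uB)(x_i),\qquad\chi=\chi_0\bigl(b^{C_1}M^{-1/2}\|B\|_2\bigr).
\]
Here $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes beyond
$2$. By Lemma~\ref{lm:lln}, the event $\|B\|_2\ge M^{1/2}b^{-C_1}$ has
probability $O_\prec(b^{C_1-C})$. Moreover
\begin{equation}\label{eq:Xi}
|\Xi_i|\le M^{-1/2}b^{-C_1-C},\qquad
|\nabla_j\chi|\,|\nabla(uB)|+|\nabla_x\nabla_yu|\le M^{-1}b^{-C},
\end{equation}
with $C$ independent of $C_1$. Put $D=\|\Sigma-Y-\Xi\|^2$, so that
$\|\Xi\|^2\le2(D+\cD)$.

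\begin{lm}[Control of the terms containing $\Xi$]\label{lm:Xi}
One can choose $C_1$, and then $\delta$, such that up to errors
$O_\prec(b^4)$
\begin{equation}\label{eq:repl}
\begin{gathered}
\av{\dv\Xi}=-\av{\chi(B,TuB)}+n_e\tr(Tu),\\
\|\Xi\|^2=n_e\av{\chi^2(B,uTuB)},\qquad\av{\Xi\cdot Y}=0 .
\end{gathered}
\end{equation}
Moreover, for $1\le m\le m_0$,
\begin{equation}\label{eq:cross}
|\av{\Xi\cdot X}-J(u)|+|\av{\Xi\cdot X^{[m]}}|\prec b+b^{4/3}(D+\cD).
\end{equation}
\end{lm}
\begin{proof}
Consider the left sides of (\ref{eq:repl}), and $\cT_m$ and
$\|\Xi^{(m)}\|^2$ for $Z=\Xi$. In the last quantity we discard the pairs of
paths that meet again. By the proof of (\ref{eq:c1}) they contribute
$O_\prec(M^{-1}b^{-2C_1-C})$.

After an expansion in the $\varphi_p$, each of these quantities is a
combination of sums $S$ as in (\ref{eq:lln}). The coefficients depend on $B$,
but they are bounded because of $\chi$. Replacing each $S$ by its integral
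thus costs $O_\prec(M^{-c}b^{-2C_1-C})$, where $c>0$ depends only on $m$.

Next we drop the terms containing $\nabla\chi$. We also replace $\chi$ by $1$
in the terms that have no other dependence on $B$. By (\ref{eq:Xi}) these
terms are $O_\prec(b^{-C})$ pointwise, with $C$ independent of $m$ and $C_1$.
So this step costs $O_\prec(b^{C_1-C})$. Fix $C_1$ so that this is
$O_\prec(b^4)$.

By (\ref{eq:c1}) and (\ref{eq:Xi}) there is now an $m_1$, independent of
$\delta$, such that $\cT_m$ and $\|\Xi^{(m)}\|^2$ are $O_\prec(b^4)$ for
$m\ge m_1$. The replacements are therefore needed only for $m<m_1$. We fix
$\delta$ so small that their cost is $O_\prec(b^4)$, and that the same holds
for the other errors of the form $M^{-c}b^{-C}$ in this section.

This proves (\ref{eq:repl}). For the last relation there, the integral is
$q\chi\int Y\cdot\nabla(uB)$, which is negligible by (\ref{eq:q}). With the
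same precision we get $\cT_0=-J(u)$. For $1\le m<m_1$ we get
\begin{align*}
\cT_m&\prec n^{m+2}\|A\|_{\rm HS}^{m+1}\|T^{1/2}uT^{1/2}\|+b^4\prec b,\\
\|\Xi^{(m)}\|^2&\prec n^{2m+1}\|A\|^{2m}\av{\chi^2(B,uTuB)}+b^4
\prec b^{8/3}\|\Xi\|^2+b^4 ,
\end{align*}
where the last step uses Lemma~\ref{lm:ker}(b). Now (\ref{eq:c2}) gives
(\ref{eq:cross}).
\end{proof}

The relation $\av{\Xi\cdot Y}\approx0$ is the reason why the kinetic energy
can serve two purposes. The field $\Xi$ moves the two species in opposite
directions, while $Y$ moves them together.

\begin{proof}[End of the proof of Theorem~\ref{thm:cell}]
We evaluate the terms in (\ref{eq:id}). By Lemmas~\ref{lm:ker}(c) and
\ref{lm:lln}, and since $a_{+-}+a=-\eps a/(2\theta_+\theta_-)$,
\[
\Av{\sum_{i<j}(\cP_{b^2}G')_{ij}}
=-4\pi\bar a\,\eps M\nu^2+O(\nu^2\log M)+O_\prec(b^4).
\]
Use Lemma~\ref{lm:ker}(d) with $\mu_2\le C$, and apply (\ref{eq:lln}) to
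$k\cdot\nabla_xu_0$ and $|\nabla_xu_0|^2$. This gives
\[
\Av{\sum_{i\ne j}|k^\infty_{ij}|^2-|k_{ij}|^2}
=2J(u_0)+n_e^2\tr(u_0Tu_0)+O(\nu^2\log M)+O_\prec(b^4).
\]
Since $\tr(V_b-V_b')\le C/M$, (\ref{eq:lln}) also gives
\[
\av\Pi\ge\tfrac12(1-\eta)\bigl[\av{(B,V''B)}-n_e\tr V''\bigr]-C\nu-O_\prec(b^4).
\]
Next, $\cD\ge\eta\cD+(1-\eta)\|\Sigma-Y\|^2$, and by (\ref{eq:ibp})
\[
\|\Sigma-Y\|^2=D+\av{\dv\Xi}-\|\Xi\|^2-2\av{\Xi\cdot X}-2\av{\Xi\cdot Y}.
\]
We insert (\ref{eq:repl}). By (\ref{eq:ric}), the terms quadratic in $B$ add
up to $1-\eta$ times the expectation of
\[
\tfrac12(1-\chi)(B,V''B)+(\chi-\chi^2)\,n_e(B,uTuB)\ge0 .
\]
The traces add up to $1-\eta$ times
$n_e\tr(Tu)-\frac12n_e\tr V''=-n_e^2\tr(uTu)$.

Finally, use (\ref{eq:cross}), then (\ref{eq:c4}) with $Z=Y+\Xi$, and then
Lemma~\ref{lm:bog}. The result is
\begin{multline*}
(\Psi,\wH\Psi)\ge\cB(\nu)-4\pi\bar a\,\eps M\nu^2-C(\nu+\nu^2\log M)\\
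+\eta\cD+\tfrac12D-O_\prec\bigl(b^{1/6}+b^{4/3}(D+\cD)\bigr).
\end{multline*}
The second line is at least $-\nu$, because $\eta=b^{7/6}$ and $\nu>b^{1/7}$.
\end{proof}

\section{Lower bound in a cell with any number of particles}\label{sec:ind}

We return to the original units. Put $t_\ell=t_0(1+1/\log M)$.

\begin{thm}[No collapse]\label{thm:ind}
There are $c_1,C_0>0$ such that the following holds for small $\lambda$ and
$\eps>0$. If $1/2\le\xi\le c_1\lambda/\eps$ and $|Y|^2\le\lambda\xi^{-3}$,
then for all $y$ and all numbers of particles
\begin{equation}\label{eq:ind}
h_{Q,Y}-t_\ell W_y\ge\lambda\xi^{-3}n-C_0\xi^{-5}|Q| .
\end{equation}
\end{thm}
\begin{proof}
\emph{Cells with $\xi\le1$.} We have $\eps\le2c_1\lambda$. If $c_1$ is small,
(\ref{eq:born}) gives $|g_{+-}|\le(1-c\lambda)\sqrt{g_{++}g_{--}}$. The matrix
$g$ is therefore at least $c\lambda^2$. Let $\rho(z)=\sum_iw(x_i-z)$. For any
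constant $s>0$ the potential energy is at least
\[
c\lambda^2\int_Q\rho^2-C\lambda n
\ge s\lambda\sum_i(w*1_Q)(x_i)-Cs^2|Q|-C\lambda n .
\]
The kinetic energy is at least $\frac14\sum_i(-\Delta_i)-4\lambda n$, and
$t_\ell W_y\le2t_0\lambda n$. The mean of $w*1_Q$ over $\Lambda$ is close to
$1$, and $\lambda\ell^2\to0$ as $\lambda\to0$ because $\ell\le K$. Hence
$-\frac14\Delta+s\lambda\,w*1_Q\ge s\lambda/2$ on $\Lambda$ for small
$\lambda$. Taking $s$ large, depending on $t_0$, we obtain (\ref{eq:ind}) with
$C_0\ge Cs^2$.

\emph{The induction step.} Let $\xi>1$, and assume the theorem for cells with
parameter at most $0.9\,\xi$. Lemma~\ref{lm:slide}(b) gives
\begin{equation}\label{eq:sub}
h_{Q,Y}-(1+3\eta)t_\ell W_y\ge1.3\,\lambda\xi^{-3}n-32\,C_0\xi^{-5}|Q|,
\qquad\eta=c/K .
\end{equation}
Here we used that $t_{\ell_j}\ge(1+3\eta)t_\ell$ and that every particle lies
in $\Lambda_1$ or $\Lambda_2$. If $\nu\ge104\,C_0K^2$, then (\ref{eq:sub})
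implies (\ref{eq:ind}).

Otherwise $\nu\le K^3$, provided $\lambda_0$ is small depending on $C_0$. Under
the same proviso (\ref{eq:sub}) yields $\wH-(1+3\eta)t_\ell\wW_y\ge-K^6$ for
all particle numbers. Thus Theorem~\ref{thm:cell} applies. In rescaled units
it suffices to prove
\begin{equation}\label{eq:goal}
\wH-t_\ell\wW_y\ge2K^3\nu-\tfrac12C_0K^5 .
\end{equation}

Let $E_<$ be the spectral projection for $\wH\le K^8$, and $E_>=1-E_<$. As
$\wW_y\ge0$,
\[
\wW_y\le(1+\eta)E_>\wW_yE_>+(1+\eta^{-1})E_<\wW_yE_< .
\]
We have $(1+\eta)t_\ell\wW_y\le(1-\eta)(\wH+K^6)$. On the range of $E_>$ we
therefore get the lower bound $\eta K^8-K^6\ge2K^3\nu$.

On the range of $E_<$ we use Theorem~\ref{thm:cell}. Since $\eps M\le c_1K$
and $\log M=K^{1/2}$, the lower bound there is
\begin{equation}\label{eq:low}
\cB(\nu)-C(c_1K+K^{1/2})\nu^2-Ct_0K(1+\nu).
\end{equation}
If $\nu\le K^2$, this is at least $2K^3\nu-CK^5$. If $\nu\ge K^2$, we keep
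only $|p|\le cK$ in $\cB$. As $R\le1/K$, this gives
\[
\cB(\nu)\ge c\sum_{0<|p|\le cK}\nu^2p^{-2}\ge cK\nu^2 .
\]
For small $c_1$, (\ref{eq:low}) is then at least
$\frac c2K\nu^2\ge2K^3\nu-CK^5$. These constants do not depend on $C_0$. So
(\ref{eq:goal}) holds if $C_0$ is large.
\end{proof}

The constants have been chosen in the order $\delta$, $t_0$, $c_1$, $C_0$,
$\lambda_0$. From now on $\lambda\le\lambda_0$ is fixed.

\section{Completing the proof of the lower bound}\label{sec:lower}

Fix a large number $P$. The symbol $o(1)$ refers to $\eps\to0$ at fixed $P$,
and is uniform in $N$. Let $Q$ be a cube with $\lambda\xi^{-3}=PL^{-2}$. Then
$\xi\to\infty$, and $\xi\le c_1\lambda/\eps$ if $P$ is large. We measure
lengths in units of $L$ and energies in units of $L^{-2}$. The side
$l=\ell/L$ of $\Lambda$ is of order $K\eps^{1/2}$. To $n$ particles in
$\Lambda$ we assign the density $\bar\rho=\eps^{5/2}n/l^3$. Let
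\[
U_P(\rho)=\min\{U(\rho),P\rho/2\},\qquad
\cK(\rho,p)=\sup_{|y|^2\le P}\,(y\cdot p-|y|^2\rho).
\]
The function $\cK$ is non-negative and convex, and it is $P$-Lipschitz in
$\rho$. It equals $|p|^2/(4\rho)$ when $|p|\le2\sqrt P\rho$. Choose
$\chi\in C_c^\infty(\Lambda)$, a rescaled copy of a fixed function, with
$0\le\chi\le1$ and $\int\chi\ge(1-P^{-2})l^3$.

\begin{lm}[Local energy and gradient energy]\label{lm:local}
With $B=\sum_i\nabla\chi(x_i)$,
\[
h_{Q,0}\ge\kappa\,1_{\bar\rho\ge1/P}\,\cK(n,B)+\eps^{-5/2}l^3U_P(\bar\rho)
-(2P^{-1/2}+o(1))\,n .
\]
\end{lm}
\begin{proof}
We first show that for $|Y|^2\le P$
\begin{equation}\label{eq:loc}
h_{Q,Y}\ge\eps^{-5/2}l^3U_P(\bar\rho)-o(1)\,n .
\end{equation}
If $\nu\ge2C_0K^2$, Theorem~\ref{thm:ind} gives $h_{Q,Y}\ge Pn/2$. Otherwise
it gives (\ref{eq:hyp}). Then either the ground state energy of $\wH$ exceeds
$K^8$, which is more than enough, or it obeys (\ref{eq:cell}).

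In the units of (\ref{eq:cell}) the allowed error is $o(K^3\nu)$, and
$\nu+\nu^2\log M\le CK^{5/2}\nu$. For $K\le\nu\le2C_0K^2$ we have
$\nu\to\infty$ and $(R+K^{-2})\sqrt\nu\to0$. Viewing $\cB$ as a Riemann sum
for (\ref{eq:lhy}), we get from Fatou's lemma
\[
\cB(\nu)\ge(1-o(1))\tfrac{512\sqrt\pi}{15}(\bar a\nu)^{5/2}.
\]
For $\nu\le K$ the right side is itself $o(K^3\nu)$, and $\cB\ge0$ suffices.
This proves (\ref{eq:loc}), and with it the lemma when $\bar\rho<1/P$.

For $Y=y\chi$ an integration by parts gives
\[
h_{Q,0}\ge h_{Q,Y}+\kappa(y\cdot B-|y|^2n).
\]
We apply the IMS formula with a partition of unity in the variable
$B\in\R^3$, whose pieces have diameter $n/P$. On each piece a fixed $y$
attains $\cK(n,B)$ up to $2nP^{-1/2}$. The localization error is at most
$C_P\,n/(nl^2)^2$. This is $o(1)n$ when $\bar\rho\ge1/P$, since then
$nl^2\ge c_PK^5$.
\end{proof}

Let $m=\eps^{5/2}N$. For a configuration of $N$ particles, let $\bar\rho(z)$
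be the density in $\Lambda+z$, and let
$\rho(z)=\eps^{5/2}l^{-3}\sum_i\chi(x_i-z)$. Then $\rho\le\bar\rho$,
$\int\bar\rho=m$ and $\int(\bar\rho-\rho)\le mP^{-2}$. The function $U_P$ is
$CP$-Lipschitz and satisfies $U_P\ge-C\rho$. We write $\eta$ for quantities of
size $CP^{-1/2}+o(1)$. Lemmas~\ref{lm:slide}(a) and \ref{lm:local} give the
following bound by a multiplication operator:
\[
\eps^{5/2}H_N\ge\int\bigl[(1-\eta)1_{\rho\ge1/P}\,\cK(\rho,\nabla\rho)
+U_P(\rho)\bigr]dz-\eta m .
\]

It remains to remove the cutoffs. Let $\rho_P>0$ solve $U(\rho)=P\rho/2$, and
put
\[
\rho'=\Gamma(\rho)=\min\{(\sqrt\rho-P^{-1/2})_+^2,\ \rho_P\}.
\]
We have $0\le\Gamma'\le1$ and $\rho\Gamma'^2\le\Gamma$. Replacing $y$ by
$\Gamma'y$ therefore shows that
$\cK(\rho',\nabla\rho')\le1_{\rho\ge1/P}\,\cK(\rho,\nabla\rho)$. The function
$U$ decreases only on a bounded interval, and $|U'|\le C\rho$ there. Hence
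$U(\rho')\le U_P(\rho)+CP^{-1/2}\rho$.

Let $j$ be the probability density proportional to $e^{-2\sqrt P|z|}$, and
put $\phi^2=j*\rho'$. Then $|\nabla\phi^2|\le2\sqrt P\phi^2$. By convexity,
\[
\int|\nabla\phi|^2=\int\cK(\phi^2,\nabla\phi^2)\le\int\cK(\rho',\nabla\rho').
\]
Since $|p|\le\cK(\rho,p)+\rho$, we also have
\[
\|\phi^2-\rho'\|_1\le CP^{-1/2}\Bigl(\int\cK(\rho',\nabla\rho')+m\Bigr).
\]
As $U$ is the sum of a convex and a Lipschitz function,
$\int U(\phi^2)\le\int U(\rho')+C\|\phi^2-\rho'\|_1$. Using $U\ge-C\rho$ once
more, we arrive at
\begin{equation}\label{eq:lower}
\eps^{5/2}H_N\ge(1-\eta)\,\cE(\phi)-\eta m,\qquad\int\phi^2\le m .
\end{equation}
Here $\phi$ depends on the configuration, but always $\cE(\phi)\ge I(m)$.
Letting $\eps\to0$ and then $P\to\infty$ proves the lower bound in
(\ref{eq:main}).

\section{The upper bound and the shape of the droplet}\label{sec:upper}

We return to the original units. The trial state is built from local
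Bogolubov states, as in Solovej's upper bound for the charged gas \cite{S}.
Such states capture the $\rho^{5/2}$ term only for soft potentials
\cite{ESY}. We therefore treat short distances separately, as is done with a
Jastrow factor in \cite{BB}. We use a change of variables instead, which
preserves the norm.

\begin{lm}[Trial state]\label{lm:trial}
Let $0\le\phi\in C_c^\infty(\R^3)$ and suppose that
$\eps^{5/2}N\to m\in(\int\phi^2,\infty)$. Then
$\limsup\eps^{5/2}L^2E(N)\le\cE(\phi)$.
\end{lm}
\begin{proof}
Fix a large $P$ and put $r_0=P^3$. Constants may depend on $\lambda$ and
$\phi$, and dependence on $P$ is indicated. The energy we are after is of
order $\eps^5L^3\sim\eps^{1/2}$.

\emph{Step 1: Softening the potential.} For each pair of species choose a
smooth radial $\tilde f=1-\omega$ that equals $f$ for $|x|\ge r_0$ and
satisfies
\[
|\nabla^j\omega|\le C_j(r_0+|x|)^{-1-j},\qquad
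\int_{|x|<r_0}\tilde f^2=\int_{|x|<r_0}f^2 .
\]
To obtain it, smooth out $a_{\sigma\tau}/|x|$ on the scale $r_0$ and add a
bump of height $O(1/r_0)$. Put $\tilde V=2\Delta\tilde f/\tilde f$. Then
$\|\tilde V\|_1\le C$ and
\begin{equation}\label{eq:soft}
\int\tilde V\tilde f=8\pi a_{\sigma\tau},\quad
\int\tilde V=8\pi a_{\sigma\tau}+O(r_0^{-1}),\quad
\int|\nabla\omega|^2+\tfrac12\tilde V\tilde f^2=4\pi a_{\sigma\tau}.
\end{equation}

Let $\Theta$ be the radial diffeomorphism that carries $\tilde f^2dx$ to
$f^2dx$. It is the identity for $|x|\ge r_0$, and it is bi-Lipschitz uniformly
in $r_0$. Let it act on the relative coordinate of two particles. The
associated unitary maps $\psi=\tilde f\zeta$ to $f\cdot(\zeta\circ\Theta^{-1})$.

Let ${\mathcal W}(\psi)$ be the two-body energy of the image of $\psi$, minus
the kinetic energy of $\psi$. After the change of variables it is the integral
of a quadratic expression in $\psi$ and $\nabla\psi$. The coefficients are
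bounded by $C_P$ and supported in $|x-y|\le r_0$. The ground state
representations with respect to $f$ and $\tilde f$ give
\begin{equation}\label{eq:W}
{\mathcal W}(\psi)\le\int\tilde V|\psi|^2
+C\int_{|x-y|<r_0}|(\nabla_x-\nabla_y)(\psi/\tilde f)|^2 .
\end{equation}

\emph{Step 2: A quasi-free state.} Let
\[
\Phi_\sigma=\theta_\sigma^{1/2}\eps a^{-3/2}\phi(\cdot/L),\qquad
\rho=\Phi_+^2+\Phi_-^2,\qquad\psi_{\sigma\tau}=\Phi_\sigma\Phi_\tau .
\]
Define $2\times2$ matrices
$\Omega_z(p)=(\psi_{\sigma\tau}(z)\widehat\omega_{\sigma\tau}(p))$ and
\[
\alpha_z=-\frac{\Omega_z}{\sqrt{1+4|\Omega_z|}},\qquad
\gamma_z=\frac12\Bigl(\frac{1+2|\Omega_z|}{\sqrt{1+4|\Omega_z|}}-1\Bigr).
\]
They satisfy $\alpha_z^2=\gamma_z(1+\gamma_z)$, and we regard them as Fourier
multipliers. Let $\chi_z$ be the translate by $z$ of an even, smooth,
$L^2$-normalized bump of width $P/\eps$. Put
$\alpha=\int\chi_z\alpha_z\chi_z\,dz$ and $\gamma=\int\chi_z\gamma_z\chi_z\,dz$.
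These operators are real, $\gamma$ is trace class, and
$\left(\begin{smallmatrix}\gamma&\alpha\\\alpha&1+\gamma\end{smallmatrix}\right)\ge0$.
Hence there is a mixed quasi-free state on Fock space with condensate $\Phi$
and truncated two-point functions $\gamma,\alpha$ (see \cite{N}).

We have $|\Omega_z|\le C\eps^2/p^2$, with rapid decay for large $p$. Both
$\gamma_z$ and $\alpha_z'=\alpha_z+\Omega_z$ are bounded by
$C\min(|\Omega_z|,|\Omega_z|^2)$. Their kernels $\check\gamma_z$ and
$\check\alpha_z'$ are thus $O(\eps^3)$, with first derivatives
$O(\eps^4|\log\eps|)$ and second derivatives $O(\eps^4)$. On the scale
$p\sim\eps$ the matrix $\Omega_z$ converges to a matrix of rank one with
eigenvalue $s=4\pi a\rho(z)/p^2$.

Let $|x-y|\le r_0$ and $z=(x+y)/2$. Averaging $\psi$ with the weight $\chi^2$
changes it by $O(P^2\eps^3)$, and $\omega=O(P^{-3})$. Therefore
\begin{align*}
\Phi(x)\Phi(y)+\alpha(x,y)&=\psi(z)\tilde f(x-y)+\check\alpha_z'(0)
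+O(\eps^3/P)+o(\eps^3),\\
\gamma(x,y)&=\check\gamma_z(0)+o(\eps^3).
\end{align*}
The first expression, divided by $\tilde f$, has gradient $O_P(\eps^3)$. By
Wick's rule the last term of (\ref{eq:W}) then contributes at most
$O_P(\eps^6)+C\eps^5\int|\nabla\omega|^2$ per unit volume, and
$\int|\nabla\omega|^2\le C/r_0$. The pair density is
\[
(\Phi_x\Phi_y+\alpha_{xy})^2+\Phi_x^2\gamma_{yy}+\Phi_y^2\gamma_{xx}
+2\Phi_x\Phi_y\gamma_{xy}+O(\eps^6).
\]
The kinetic energy is
\[
\int|\nabla\sqrt\rho|^2
+(2\pi)^{-3}\iint\bigl(p^2+O(\eps^2P^{-2})\bigr)\tr\gamma_z(p)\,dp\,dz .
\]

We add these contributions, using (\ref{eq:soft}). The terms with
$\gamma_{xx}$ and $\gamma_{yy}$ are negligible, since
$\sum_\sigma a_{\sigma\tau}\theta_\sigma=O(\eps)$. Up to
$(O(1/P)+o(1))\eps^5$, the energy density is $|\nabla\sqrt\rho|^2$ plus
\[
4\pi\sum a_{\sigma\tau}\psi_{\sigma\tau}^2
+\int\frac{dp}{(2\pi)^3}\Bigl[p^2\tr(\gamma_z-\Omega_z^2)
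+8\pi\sum a_{\sigma\tau}\psi_{\sigma\tau}(\alpha_z'+\gamma_z)_{\sigma\tau}\Bigr].
\]
The first sum equals $-4\pi\eps a\rho^2$. By dominated convergence on the
scale $p\sim\eps$, the integrand may be replaced by
\[
p^2\bigl(\tfrac12\sqrt{1+4s}-\tfrac12-s+s^2\bigr)=\tfrac12F(p^2,8\pi a\rho).
\]
By (\ref{eq:lhy}), the expectation of
$\sum_i-\Delta_i+\sum_{i<j}{\mathcal W}_{ij}$ is thus at most
\begin{equation}\label{eq:up}
\eps^{-5/2}L^{-2}\bigl(\cE(\phi)+C/P+o(1)\bigr).
\end{equation}

\emph{Step 3: Restoring the potential.} Let $d$ be the smallest diameter of a
triple of particles. Multiply the state by $\min\{1,(d/r_0-6)_+\}$. On the
support of this factor the pairs at distance less than $r_0$ are disjoint and
far from all other particles. Applying $\Theta$ to each such pair is an
injective map which creates no new close pairs. It therefore induces an
isometry. The expectation of $H$ in the image is exactly the expectation of
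$\sum-\Delta_i+\sum{\mathcal W}_{ij}$ in the cut-off state.

By Wick's rule, for $j\le5$ the $j$-particle densities of the quasi-free state
are $O(\eps^{2j})$. The same holds if $|\Psi|^2$ is replaced by
$|\nabla_1\Psi|^2$. They are supported in a region of volume $CL^3$ in each
variable. The cutoff acts only where some triple has diameter at most $7r_0$.
We bound the indicator of this event by the number of such triples. The
cutoff then raises the energy by at most
\[
C_P\,\eps^6L^3(1+\eps^4L^3)=O_P(\eps)=o(\eps^{1/2}).
\]
We have thus found a state of trace at most one whose energy obeys
(\ref{eq:up}).

In the quasi-free state the particle number has mean
$\eps^{-5/2}(\int\phi^2+o(1))$ and variance $o(\eps^{-5})$, because
$\tr\gamma=O(\eps^{-3/2})$. By (\ref{eq:lower}), $E(n)\ge-CnL^{-2}$. The
sectors with $n>N$ therefore contribute at least $-o(NL^{-2})$. The others
contribute at least $E(N)$, since $0\ge E(n)\ge E(N)$ for $n\le N$. Now let
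$P\to\infty$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:main}]
It suffices to prove the upper bound in (\ref{eq:main}) along sequences with
$\eps^{5/2}N\to m\in[0,\infty]$. For $m=0$ use $E(N)\le0$. For $0<m<\infty$
use Lemma~\ref{lm:trial} and the continuity of $I$. For $m=\infty$, divide the
particles into groups of size $\lfloor m'\eps^{-5/2}\rfloor$, use
subadditivity, and let $m'\to\infty$.

Now let $m_c<m<\infty$, and let $\Psi$ be as in the theorem. By
(\ref{eq:lower}), the random function $\phi$ satisfies
$\av{\cE(\phi)}\le I(m)+CP^{-1/2}+o(1)$, while $\cE(\phi)\ge I(m)-o(1)$
always. Let $\eps\to0$ and then $P\to\infty$. By Markov's inequality and the
compactness of minimizing sequences, the $L^2$ distance from $\phi$ to the set
of minimizers tends to zero in probability.

In particular $\int\rho'=\int\phi^2\to m$. As $\rho'\le\bar\rho$, it follows
that $\|\bar\rho-\rho'\|_1\to0$. Finally, $\bar\rho$ is the empirical measure
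averaged over a distance $l\to0$, and $\phi^2$ is $\rho'$ averaged over a
distance $P^{-1/2}$. So the empirical measure is close to $\phi^2dx$ in the
bounded-Lipschitz distance.
\end{proof}

\begin{thebibliography}{MNO}
\bibitem[AS]{AS} A.K. Arora and C. Sparber, {\it Self-bound vortex states in
nonlinear Schr\"odinger equations with LHY correction}, arXiv:2112.09213.
\bibitem[BB]{BB} G. Basti, M. Brooks, S. Cenatiempo, A. Olgiati and
B. Schlein, {\it The Lee-Huang-Yang energy for a dilute gas of hard spheres:
an upper bound}, arXiv:2603.13084; see also arXiv:2609.25314.
\bibitem[BCS]{BCS} G. Basti, S. Cenatiempo and B. Schlein, {\it A new second
order upper bound for the ground state energy of dilute Bose gases}, Forum
Math. Sigma {\bf 9}, e74 (2021).
\bibitem[BoS]{BoS} C. Boccato and R. Seiringer, {\it The Bose gas in a box
with Neumann boundary conditions}, Ann. Henri Poincar\'e {\bf 24}, 1505--1560
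(2023).
\bibitem[BS]{BS} B. Brietzke and J.P. Solovej, {\it The second-order
correction to the ground state energy of the dilute Bose gas}, Ann. Henri
Poincar\'e {\bf 21}, 571--626 (2020).
\bibitem[Br]{Br} M. Brooks, {\it Diagonalizing Bose gases in the
Gross-Pitaevskii regime and beyond}, arXiv:2310.11347.
\bibitem[Ca]{Ca} C.R. Cabrera et al., {\it Quantum liquid droplets in a
mixture of Bose-Einstein condensates}, Science {\bf 359}, 301--304 (2018).
\bibitem[CLY]{CLY} J.G. Conlon, E.H. Lieb and H.-T. Yau, {\it The $N^{7/5}$
law for charged bosons}, Commun. Math. Phys. {\bf 116}, 417--448 (1988).
\bibitem[Da]{Da} D. Daners, {\it Heat kernel estimates for operators with
boundary conditions}, Math. Nachr. {\bf 217}, 13--41 (2000).
\bibitem[ESY]{ESY} L. Erd\H os, B. Schlein and H.-T. Yau, {\it Ground-state
energy of a low-density Bose gas: a second-order upper bound}, Phys. Rev. A
{\bf 78}, 053627 (2008).
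\bibitem[FS]{FS} S. Fournais and J.P. Solovej, {\it The energy of dilute Bose
gases}, Ann. of Math. {\bf 192}, 893--976 (2020); {\it II: The general case},
Invent. Math. {\bf 232}, 863--994 (2023).
\bibitem[HH]{HH} F. Haberberger, C. Hainzl, P.T. Nam, R. Seiringer and
A. Triay, {\it The free energy of dilute Bose gases at low temperatures},
arXiv:2304.02405.
\bibitem[L]{L} J.O. Lee, {\it Ground state energy of dilute Bose gas in small
negative potential case}, arXiv:0803.0533.
\bibitem[LHY]{LHY} T.D. Lee, K. Huang and C.N. Yang, {\it Eigenvalues and
eigenfunctions of a Bose system of hard spheres and its low-temperature
properties}, Phys. Rev. {\bf 106}, 1135--1145 (1957).
\bibitem[LSe]{LSe} E.H. Lieb and R. Seiringer, {\it Derivation of the
Gross-Pitaevskii equation for rotating Bose gases}, Commun. Math. Phys.
{\bf 264}, 505--537 (2006).
\bibitem[LS]{LS} E.H. Lieb and J.P. Solovej, {\it Ground state energy of the
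two-component charged Bose gas}, Commun. Math. Phys. {\bf 252}, 485--534
(2004).
\bibitem[Li]{Li} P.-L. Lions, {\it The concentration-compactness principle in
the calculus of variations. The locally compact case}, Ann. Inst.
H. Poincar\'e Anal. Non Lin\'eaire {\bf 1}, 109--145 and 223--283 (1984).
\bibitem[LX]{LX} W. Liu and L. Xu, {\it Ground-state solution of quantum
droplets in Bose-Bose mixtures}, arXiv:2604.00889.
\bibitem[MNO]{MNO} A. Michelangeli, P.T. Nam and A. Olgiati, {\it Ground state
energy of mixture of Bose gases}, Rev. Math. Phys. {\bf 31}, 1950005 (2019).
\bibitem[N]{N} P.T. Nam, {\it Bogoliubov theory and bosonic atoms},
arXiv:1109.2875.
\bibitem[O]{O} M. Olivieri, {\it A Lee-Huang-Yang type expansion for the
thermodynamic energy density of a dilute mixture of Bose gases},
arXiv:2505.15976.
\bibitem[Ou]{Ou} E.M. Ouhabaz, {\it Analysis of Heat Equations on Domains},
Princeton University Press (2005).
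\bibitem[P]{P} D.S. Petrov, {\it Quantum mechanical stabilization of a
collapsing Bose-Bose mixture}, Phys. Rev. Lett. {\bf 115}, 155302 (2015).
\bibitem[Se]{Se} G. Semeghini et al., {\it Self-bound quantum droplets of
atomic mixtures in free space}, Phys. Rev. Lett. {\bf 120}, 235301 (2018).
\bibitem[S]{S} J.P. Solovej, {\it Upper bounds to the ground state energies of
the one- and two-component charged Bose gases}, Commun. Math. Phys.
{\bf 266}, 797--818 (2006).
\bibitem[St]{St} R.S. Strichartz, {\it Multipliers on fractional Sobolev
spaces}, J. Math. Mech. {\bf 16}, 1031--1060 (1967).
\bibitem[YY]{YY} H.-T. Yau and J. Yin, {\it The second order upper bound for
the ground energy of a Bose gas}, J. Stat. Phys. {\bf 136}, 453--503 (2009).
\bibitem[Y]{Y} J. Yin, {\it The ground state energy of dilute Bose gas in
potentials with positive scattering length}, arXiv:0808.4066.
\end{thebibliography}
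\end{document}
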